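# The plurigenera of a conic bundle are birational invariants of the threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to S$ be a standard conic bundle over a rational surface, with discriminant $\Delta$. We prove that the numbers $h^0(S,m(2K_S+\Delta))$, the plurigenera of the associated quaternion order, depend only on the function field of $X$. So does the Euler lattice of the minimal model of the order. We recover this lattice from the Stokes data of the quantum connection of any smooth projective model of $X$.

## 1. Introduction

We work over $\mathbb C$. A *standard conic bundle* $\pi:X\to S$ is a flat morphism from a smooth projective threefold to a smooth projective surface, with $-K_X$ relatively ample and relative Picard number one. Throughout, $S$ is rational and $\Delta$ is the discriminant.

Standard conic bundles correspond to terminal quaternion orders on $S$, and $L=K_S+\frac12\Delta$ is the canonical divisor of the order. Put
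$$P_m(X/S)=h^0\big(S,m(2K_S+\Delta)\big).$$
Call $X/S$ *minimal* if $L$ is nef.

The minimal model program for orders [CI], [CHI] shows that the $P_m$ are invariant under fibrewise birational maps. When $L$ is big they form the Hilbert function of the canonical model of the order, whose singularities are classified in [CHI]. But a birational map of threefolds need not preserve the fibration. The question is how much of the order the threefold itself remembers.

**Previous results.**

- Sarkisov [Sa] proved that if $|4K_S+\Delta|\ne\emptyset$, every birational map to another standard conic bundle is fibrewise.
- Cavenaghi, Katzarkov, Pomerleano and Zhang [CKPZ] proved Shokurov's conjecture that $X$ is irrational if $P_1\neq0$. They use a version of the atoms of [KKPY].
- Prokhorov and Shokurov [PS] study conic bundles by the Sarkisov program, with results valid outside a birationally bounded class. They express the hope that $\dim|m(2K_S+\Delta)|$ has a definition independent of the conic bundle structure.

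**New results.**

**Theorem A.** *Let $X/S$ and $X'/S'$ be standard conic bundles over rational surfaces. If $X$ and $X'$ are birational, then $P_m(X/S)=P_m(X'/S')$ for all $m\ge1$. In particular the two orders have the same Kodaira dimension.*

The theorem of [CKPZ] follows from the case $X'=\mathbb P^1\times\mathbb P^2$. We do not use it.

Write $K(Y)$ for topological $K^0$ modulo torsion, with its unimodular Euler form $\chi$. Let $B(X)=\ker(\pi_*:K(X)\to K(S))$. This is the part of $K(X)$ that belongs to the order.

**Theorem B.** *If $X/S$ and $X'/S'$ are minimal and $X,X'$ are birational, then $(B(X),\chi)\cong(B(X'),\chi)$. Moreover $K_S^2$, $K_S\cdot\Delta$ and $\Delta^2$ are the same for both.*

Both theorems rest on the following intrinsic description, whose terms are defined in §§2–3.

**Theorem C.** *Let $X/S$ be minimal and let $Y$ be any smooth projective threefold birational to $X$. Then $Y$ converges, and the lattice $\Lambda_{c\,\mathrm{pt}}(Y)$ is compatible with the Stokes decomposition for some $c\in\mathbb C$. Exactly one atom of $Y$ has rank at least $3$. Its lattice is $B(X)$ and its odd multiplicity is $b_3(X)$.*

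Formal atoms do not detect $L^2$, which is why we need convergence and an integral structure.

**Sources of the method.** The main external input is Iritani's blow-up theorem [I1]. Its birational use is due to [KKPY], and eigenvalues of multiplicity at least three also appear in [Ca]. The compatibility of Stokes data with Orlov's decomposition was proved for certain toric blow-ups in [I3], and along the exceptional ray in [SS]. We also borrow ideas on framings from [HYZZ], on convergence from [Ko], on asymptotic classes from [GGI], and on WDVV recursions from [KM], [GP].

## 2. Conventions and quoted results

### 2.1 Geometry

- **(G1)** The $P_m$ are invariant under fibrewise birational maps. If some $P_m\ne0$, then $X/S$ is fibrewise birational to a minimal standard conic bundle [CI], [CHI, §2], [Sa].
- **(G2)** If $S_1\to S$ is a birational morphism of smooth surfaces, there is a standard conic bundle $X_1/S_1$ that agrees with $X/S$ away from the exceptional curves [Sa, Prop. 2.4].
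- **(G3)** If $P_1=0$, then $X$ is rational or birational to a smooth cubic threefold [Pr, §§1, 8].
- **(G4)** We have $b_3(X)=\Delta\cdot(K_S+\Delta)$. If $\Delta$ has $k\geq1$ connected components, the birational invariant $H^3(X,\mathbb Z)_{\rm tors}$ is $(\mathbb Z/2)^{k-1}$ [AM], [Pr].
- **(G5)** A birational map of smooth projective varieties factors into blow-ups and blow-downs of smooth projective varieties along smooth connected centres. The centres avoid any given open set where the map is an isomorphism, and each intermediate variety maps to one of the two ends [AKMW].

### 2.2 The quantum connection

Below, $Y$ is a point, a curve, a rational surface or a rationally connected threefold, smooth and projective of dimension $n$. Its even cohomology $H(Y)$, with complex coefficients, is generated by divisors. Curve classes are taken numerically.

Let $\star$ be the big quantum product with parameter $\tau\in H(Y)$. Put
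$$\mu=\tfrac12(\deg-n),\qquad \mathcal E=c_1+(1-\tfrac12\deg)\tau,\qquad U=\mathcal E\star .$$
The quantum connection is
$$\nabla_a=\partial_a+z^{-1}a\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu .$$

Consider the structure constants of $\star$ on $H(Y)$ and the coefficients of the characteristic polynomial of $U$ on odd cohomology. Apart from their trivial dependence on $\tau_0$, these are homogeneous series $\sum c_{\beta,I}Q^\beta e^{\tau_2\cdot\beta}\tau_{\ge4}^I$. We say that $Y$ *converges* if the $c_{\beta,I}$ grow at most exponentially in the degree of $\beta$.

In that case set $Q=1$ and let $\mathcal D_Y\subset H(Y)$ be the domain of absolute convergence. It is contractible. Let $M_Y=e^{\tau/z}+\cdots$ be the standard fundamental solution, with $z\partial_aM_Y=M_Y\circ(a\star)$. The flat sections are
$$s_\alpha=M_Y^{-1}z^{-\mu}z^{c_1}\alpha,\qquad\alpha\in H(Y).$$
We call $\alpha$ the *label* of $s_\alpha$, and put $\chi(\alpha,\beta)=(2\pi)^{-n}\big(s_\alpha(e^{-\pi i}z),s_\beta(z)\big)$.

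Let $\widehat\Gamma_Y=\prod\Gamma(1+x_i)$, the product over the Chern roots, and let $\mathrm{Ch}=(2\pi i)^{\deg/2}\mathrm{ch}$. The map $\widehat\Gamma_Y\mathrm{Ch}$ carries the Euler form to $\chi$ [GGI]. For $\kappa\in H^2\oplus H^6$, multiplication by $e^\kappa$ preserves $\chi$. So we have unimodular lattices
$$\Lambda_\kappa(Y)=e^\kappa\,\widehat\Gamma_Y\,\mathrm{Ch}\,K(Y).$$

### 2.3 Charts

Let $\varphi:Y\to Y_0$ be a blow-up with exceptional divisor $E$, or a standard conic bundle with $\Delta\neq\emptyset$. Put $h=-[E]$ or $h=-K_{Y/Y_0}$ respectively. Then $c_1(Y)=c_1(Y_0)+\iota h$ with $\iota>0$. We usually omit pull-backs.

The *chart* of $\varphi$ is the substitution $Q^\beta=y^{\varphi_*\beta}q^{h\cdot\beta}$. Here $q$ is a fixed nonzero number with a chosen logarithm, and the $y_i$ correspond to an integral basis of ample classes on $Y_0$. This gives power series in $x=(y,\tau)$.

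By homogeneity, $(\varphi_*\beta,I)$ determines $\beta$, and their sizes are comparable. Hence $Y$ converges exactly when these series converge near $x=0$. Likewise, convergence near any one point $(Q,\tau)=(0,\tau^\circ)$ is equivalent to convergence of $Y$.

The *vertical* product and fundamental solution keep only the curves contracted by $\varphi$. They are $H(Y_0)$-linear. Let $J(q)=q^h(1+O(q))$ be the vertical fundamental solution at $z=1$, $\tau=h\log q$, applied to $1$. By homogeneity, the vertical flat section whose value at $z$ is $1$ has label
$$z^{-n/2}z^{-c_1(Y_0)}J(qz^{-\iota}).\tag{1}$$

### 2.4 Iritani's theorem

Let $\widetilde Y\to Y$ be the blow-up of a connected centre $Z$ of codimension $r\in\{2,3\}$. Use its chart with $q=e^{\pi i}$. The following is [I1, Thm. 5.18], as restated in [I2], with the odd parameters set to zero.

*There are formal maps $\tau^Y(x)\in H(Y)$ and $\tau^1(x),\dots,\tau^{r-1}(x)\in H(Z)$ that together form an invertible change of the variable $\tau$. There is an invertible matrix $\Psi$ over $\mathbb C[[x,z]]$ identifying the quantum connection of $\widetilde Y$ with the sum of the pull-backs of those of $Y$ and of $r-1$ copies of $Z$. It preserves the parity and the pairing $(a(-z),b(z))$. At $x=0$ we have $\tau^Y\in H^{\ge4}(Y)$, and the $\tau^j$ are the scalars $1$ (if $r=2$) or $\pm2$ (if $r=3$).*

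The Novikov variables of $Z$ are restricted from $Y$. At our value of $q$, Iritani's shift by $\pi i\,c_1(N_Z)$ cancels his factor $q^{-c_1(N_Z)}$.

## 3. Lattices attached to eigenvalues

Suppose that $Y$ converges. Call $(\tau,\theta)\in\mathcal D_Y\times\mathbb R$ *admissible* if $U$ has the maximal number of distinct eigenvalues $u$ at $\tau$, and the numbers $\mathrm{Re}(e^{-i\theta}u)$ are distinct. Order the eigenvalues by these numbers.

The sectorial splitting theorem [Ba, Chs. 8–9] gives the *Stokes decomposition* $H(Y)=\bigoplus V_u$. Here $\dim V_u$ is the multiplicity of $u$, and for $0\ne\alpha\in V_u$,
$$\log\|s_\alpha(z)\|=-\mathrm{Re}(u/z)+o(1/|z|)$$
on every ray with argument in a neighbourhood of $[\theta-\pi,\theta]$.

Since the pairing is constant in $z$, we get $\chi(V_u,V_v)=0$ for $u<v$. So the decomposition is determined by $\chi$ and the growth filtration $\bigoplus_{v\ge u}V_v$ on the ray $\arg z=\theta$.

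Call $\Lambda=\Lambda_\kappa(Y)$ *compatible* if $\Lambda=\bigoplus(\Lambda\cap V_u)$. The *atom* of $u$ is then the unimodular lattice $(\Lambda\cap V_u,\chi)$, together with the multiplicity of $u$ on odd cohomology.

**Lemma 1.** *Compatibility and the isomorphism classes of the atoms do not depend on the admissible pair.*

*Proof.* By Gronwall's inequality in the $\tau$-directions, $\limsup|z|\log\|s_\alpha\|$ is continuous in $\tau$. So the growth filtration is locally constant on admissible pairs.

Suppose $\theta$ decreases across an inadmissible value. The new filtration is split by the old $V_u$, with some consecutive runs reversed. The new decomposition therefore arises by mutations. Mutations preserve integral semiorthogonal decompositions of a unimodular lattice, and the isometry classes of the pieces.

These two moves connect all admissible pairs, because the allowed $\tau$ form the complement of a proper analytic subset. Odd cohomology is a module over the even quantum ring. Its eigenvalues are therefore among the $u$, with locally constant multiplicities. ∎

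For $\mathbb P^1$ and $\mathbb P^2$, the lattice $\Lambda_0$ is compatible and all atoms have rank one [GGI]. A point or a curve of positive genus has only one eigenvalue. All these varieties converge.

## 4. From formal to analytic decompositions

A *framed connection* in variables $x=(y,\tau)$ is a flat connection
$$\nabla=d+z^{-1}C+(\mu-z^{-1}U)\,dz/z .$$
Here $\mu$ is a constant matrix, $U$ is a matrix of power series in $x$, and $C$ is a matrix of formal one-forms with logarithmic poles along the $y_i=0$. Flatness means
$$dC=0,\quad C\wedge C=0,\quad[U,C]=0,\quad dU=C+[C,\mu].\tag{2}$$

The residues $R_i$ of $C$ at $x=0$ raise the eigenvalues of $\mu$ by one, so they are nilpotent. Let $\nabla^\circ$ be the connection given by $\sum R_i\,dy_i/y_i$, $U(0)$ and $\mu$. There is a unique $M\in1+z^{-1}\mathrm{End}[z^{-1}][[x]]$ with $M(0)=1$ that carries $\nabla$ to $\nabla^\circ$.

Suppose $\Psi\in\mathrm{GL}(\mathbb C[[x,z]])$ carries a framed connection $\nabla'$ to $\nabla$, and put $\Psi^\circ=\Psi|_{x=0}$. Uniqueness of solutions gives
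$$\Psi^\circ M'=M\Psi.\tag{3}$$

**Lemma 2.** *Suppose that $\nabla=\bigoplus\nabla_j$, and that $U_j(0)-u_j$ is a sum of operators raising $\mu$ by positive integers, for distinct real numbers $u_j$. Then $\nabla$ converges if and only if $\nabla'$ does.*

*In that case let $\Psi^+$ be the Borel sum of $\Psi^\circ$ in direction $-\pi/2$. For small $x$, the matrix $M^{-1}\Psi^+M'$ and its inverse are bounded as $z\to0^+$.*

*Proof.* **Step 1.** In the $z$-direction, $\nabla_j^\circ$ is an exponential twist of a regular singular connection. Hence $\Psi^\circ$ is $1$-summable in all non-real directions [Ba]. Its two Borel sums are asymptotic to it on $(-\frac{3\pi}2,\frac\pi2)$ and $(-\frac\pi2,\frac{3\pi}2)$. They differ by $O(e^{-c/|z|})$ on closed subsectors of the overlaps.

Patch them to a smooth matrix $\Theta(z)$ on $\mathbb C^*$, bounded with bounded inverse. We arrange that $\Theta=\Psi^+$ for small $z>0$ and $\Theta=1$ for large $|z|$. Then $\omega=(\bar\partial\Theta)\Theta^{-1}$ has bounded support and is $O(e^{-c/|z|})$. The rest of the argument is symmetric in $\nabla$ and $\nabla'$, so assume that $\nabla$ converges.

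**Step 2.** Let $N$ be the rank. We claim that for small $x$ and $|z|\le\frac12$,
$$\|M^{\pm1}\|\le|z|^{-c'}\exp\big(c'|x|^{1/N}/|z|\big).\tag{4}$$
Along a ray $x=\varrho x_0$ we have $z\varrho\,\partial_\varrho M=M(R+O(\varrho))-RM$, where $R=\sum R_i$ is nilpotent. The power series recursion gives $\|M\|\le2$ for $\varrho\le c''|z|^{2N}$.

Make $R$ strictly triangular and conjugate by $\mathrm{diag}(\varrho^{k/N})$. Both $R$ and the term $O(\varrho)$ become $O(\varrho^{1/N})$. Gronwall's inequality, started at $\varrho=c''|z|^{2N}$, gives (4). The inverse satisfies an equation of the same type. The equation also shows that $M$ is holomorphic on a fixed ball in $x$ and entire in $1/z$.

**Step 3.** By (4), the matrix $\omega_x=\Theta^{-1}(M^{-1}\omega M-\omega)\Theta$ is uniformly bounded for small $x$. It is holomorphic in $x$ and vanishes at $x=0$, so it is uniformly small near $x=0$.

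The Neumann series for the Cauchy transform solves $\bar\partial T=\omega_xT$ with $T(\infty)=1$. The solution is holomorphic in $x$ and uniformly close to $1$. Then $M''=\Theta^{-1}M\Theta T$ is holomorphic for $z\ne0$ and equals $1$ at infinity.

The Taylor coefficients of $M''$ in $x$ have at most poles at $z=0$. Those of $M^{-1}\Theta M''=\Theta T$ are bounded. Taking asymptotic expansions, we see that $M^{-1}\Psi^\circ M''$ has no negative powers of $z$. By (3), neither has $M''^{-1}M'$. Since this matrix is $1+O(1/z)$, we get $M''=M'$.

Thus $M'$ converges, and so does $\nabla'$. On the positive ray, $M^{-1}\Psi^+M'=\Theta T$. ∎

### Consequences

We apply Lemma 2 with $\nabla'$ the quantum connection in a chart of $Y\to Y_0$, and with $\Psi$ preserving pairings. Each $\nabla_j$ will be a pulled-back quantum connection on a space $H_j$, or a connection of the same form.

The parameters of the $\nabla_j$ will together form an invertible change of $\tau$. To transfer convergence, use the coordinates in which one side is known to converge. The coordinate change then converges too, since its differential is read off from $C\cdot1$ on the other side.

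In the chart, $s_\alpha=M'^{-1}y^{-R'/z}s_\alpha^\circ$, where $s^\circ_\alpha$ is the vertical flat section with label $\alpha$. This holds as a formal identity, hence for small $q$, hence for all $q$ by analytic continuation.

The sum $\Psi^+$ intertwines the residues. So it induces an $H(Y_0)$-linear isomorphism of labels
$$A:H(Y)\to\bigoplus H_j .$$
Put $W_j=A^{-1}H_j$.

**(i)** We have $\chi(W_i,W_j)=0$ for $u_i<u_j$, and $A|_{W_j}$ preserves the pairing of flat sections. Indeed, $\Psi^+$ is asymptotic to $\Psi^\circ$ on both rays $\arg z=0$ and $\arg z=-\pi$.

**(ii)** At a general point near $x=0$, with $\theta=0$, each $V_u$ lies in some $W_j$, and $A$ maps it to the corresponding Stokes summand of $\nabla_j$. Indeed, Lemma 2 identifies the growth filtrations, and (i) applies.

**(iii)** Suppose the block with the largest $u_j$ is that of a variety $Z$, at an initial parameter with no $H^2$-component. Computing the label of $\Psi^+(z)1$ shows that, up to exponentially smaller terms as $z\to0^+$, the expression (1) equals
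$$e^{u_j/z}z^{-\dim Z/2}A^{-1}z^{-c_1(Z)}\big(\mathrm{const}+O(z)\big).$$
So the leading asymptotic coefficient of $J$ is proportional to $A^{-1}(1_Z)$. The same holds for the smallest $u_j$ on the ray $\arg z=-\pi$.

To compute these coefficients we use
$${}_1F_1(a;b;w)\sim\frac{\Gamma(b)}{\Gamma(a)}e^ww^{a-b}\qquad(w\to+\infty).\tag{5}$$
This may be differentiated in $a$ and $b$, so it holds when they have nilpotent parts.

## 5. Blow-ups

**Proposition 3.** *In the situation of §2.4, $Y$ converges if and only if $\widetilde Y$ does.*

*In that case there is a class $\kappa_0\in H^6(\widetilde Y)$ with the following property. If $\kappa|_Z=0$, then $\Lambda_\kappa(Y)$ is compatible if and only if $\Lambda_{\kappa+\kappa_0}(\widetilde Y)$ is. The atoms of $\widetilde Y$ are then those of $Y$ together with $r-1$ copies of those of $Z$.*

*Proof.* Convergence follows from Lemma 2. On odd cohomology, the characteristic polynomials multiply.

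**The exceptional blocks.** Write $\vartheta=q\,d/dq$. First let $r=2$, and choose $\eta\in H^2(Y)$ restricting to $c_1(N_Z)$. Classically $h^2+\eta h+[Z]=0$. The exceptional lines sweep out $E$, so vertically $h\star h=h^2-qh$. Hence
$$(\vartheta^2+\eta\vartheta+[Z]+q\vartheta)J=0,\qquad J=q^h\,{}_1F_1(h;1+2h+\eta;-q).$$
By (5) and the relation $h^2(h+\eta)=0$,
$$J(e^{\pi i}w)\sim e^ww^{-1-\eta}\mathcal A,\qquad\mathcal A=he^{\pi ih}\Gamma(1+h+\eta).$$

Now let $r=3$. Then $h\star h=h^2$ and $h\star h^2=h^3-qh$. Solving the resulting equation gives
$$(\vartheta J)(e^{\pi i}w)=\mathcal A\,I_{2h}(2\sqrt w),\qquad\mathcal A=he^{\pi ih}\Gamma(1+h)^2,$$
where $I$ is the modified Bessel function. Its leading asymptotic term does not depend on its order, so $\mathcal A$ is again the leading coefficient of $J$, up to a scalar.

We have
$$\mathrm{Ch}\,\mathcal O_E=\frac{-2\pi i\,he^{\pi ih}}{\Gamma(1+h)\Gamma(1-h)},\qquad \widehat\Gamma_{\widetilde Y}|_E=\widehat\Gamma_Z\,\Gamma(1-h)\,\widehat\Gamma(N_Z\otimes\mathcal O_E(1)).$$
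So in both cases $\mathcal A\,\widehat\Gamma_Z$ is proportional to $\widehat\Gamma_{\widetilde Y}\mathrm{Ch}\,\mathcal O_E$. By (iii) and $H(Y)$-linearity, a scalar multiple of $A^{-1}$ carries $\Lambda_0(Z)$ onto the lattice of $\mathcal O_E\otimes K(Z)$.

When $r=3$, passing to $\arg z=-\pi$ multiplies $\mathcal A$ by $e^{2\pi ih}$. So the block of $-2$ is spanned by the class of $\mathcal O_E(1)$.

**The block of $Y$.** By (i) and Orlov's blow-up decomposition, this block is spanned by $\mathcal O(-E)\otimes\varphi^*K(Y)$, and the $W_j$ split $\Lambda_0(\widetilde Y)$. By linearity there is a unit $a\in H(Y)$ with
$$A\big(\widehat\Gamma_{\widetilde Y}\mathrm{Ch}(\varphi^*G(-E))\big)=a\,\widehat\Gamma_Y\mathrm{Ch}\,G\qquad(G\in K(Y)).$$
As $A$ preserves $\chi$ on this block, $a=\pm\exp(a_2+a_6)$ with $a_k\in H^k(Y)$.

We claim that $a_2=0$. Let $\gamma\in H^{2n-2}(Y)$. Since $h\gamma=0$, the vertical flat section with label $\gamma$ is $z^{-\mu}z^{c_1}\gamma$. Applying $\Psi^+$ multiplies it by the bounded class $\Psi^+_Y(z)1=v_0+v_2+\cdots$. Comparing labels gives $a\gamma=(v_0+zv_2)\gamma$. Letting $z\to0$ gives $a_2\gamma=0$ for all $\gamma$, so $a_2=0$.

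Take $\kappa_0=-a_6$. Multiplication by $e^{\kappa+\kappa_0}$ preserves each $W_j$ and is trivial on the exceptional blocks. The proposition now follows from (ii) and Lemma 1. ∎

**Corollary 4.** *Every rational surface converges. Its lattice $\Lambda_0$ is compatible, with atoms of rank one.*

## 6. The formal structure of a conic bundle

Let $X/S$ be standard with $\Delta\ne\emptyset$. We use the chart of $\pi$ with $q=1$, and the following notation:

- $\xi=-K_{X/S}$;
- $p\in H^4(S)$ is the point class, and $F=\pi^*p$;
- $\ell$ is a line in a singular fibre.

### 6.1 The vertical ring

The ring $H(X)$ is free over $H(S)$ on $1,\xi$. The threefold $X$ is a divisor of class $2\xi+\Delta$ in the bundle of lines of $\mathcal V=(\pi_*\mathcal O(\xi))^\vee$, and $c_1(\mathcal V)=\Delta$. With $\gamma=\frac14\Delta^2-c_2(\mathcal V)$, this gives
$$\xi^2=-\tfrac12\Delta\xi+\gamma,\qquad 2\,\mathrm{ch}_2(T_X-T_S)=\xi^2-\xi\Delta-\tfrac12\Delta^2.\tag{6}$$

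The lines in fibres form a generically smooth family of the expected dimension one, which sweeps out $\pi^*\Delta$ once. One conic passes through a general point. So vertically
$$\xi\star\xi=\xi^2+q\Delta+4q^2.\tag{7}$$
At $q=1$ the vertical ring is therefore $H(S)\times H(S)$, through the $H(S)$-algebra maps
$$\lambda_+(\xi)=2+\tfrac14\gamma,\qquad\lambda_-(\xi)=-2-\tfrac12\Delta-\tfrac14\gamma.$$
Thus $\lambda_\pm(c_1(X))=\pm2+c^\pm\pm\frac14\gamma$, where
$$c^+=-K_S,\qquad c^-=-L.$$

On the odd cohomology $H^3(X)$, the only vertical eigenvalue is $-2$. To see this, let $\alpha\in H^{2,1}$ be an eigenvector with eigenvalue $u=\pm2$. Let $\alpha'$ be the holomorphic form it induces on the normalized curve of lines. Then
$$u\cdot i\int_X\alpha\wedge\bar\alpha=i\int\alpha'\wedge\bar\alpha'\ge0.$$
The Hodge–Riemann relations give $i\int_X\alpha\wedge\bar\alpha<0$, so $u=-2$.

### 6.2 Splitting

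For an effective class $d$ on $S$, put $m(d)=\dim|d|$.

**Proposition 5.** *The quantum connection of $X$ is formally isomorphic to $\nabla_+\oplus\nabla_-$, compatibly with pairings up to a nonzero scalar on each summand. Here $\nabla_\pm$ is the connection on $H(S)$ given by an associative product, with Euler field $c^\pm+(1-\frac12\deg)\tau_\pm$ and potential*
$$\text{classical}+\sum_{d\ne0\text{ effective}}y^de^{d\cdot\tau_{\pm,2}}\,\Phi_d(t_\pm),\qquad\Phi_d(t)=N_d^\pm\frac{t^{n_d}}{n_d!},\quad n_d=c^\pm\cdot d-1.$$
*The variable $t_\pm$ is the coefficient of $p$ in $\tau_\pm$. The pair $(\tau_+,\tau_-)$ is an invertible change of $\tau$, with initial values $\pm2\mp\frac14\gamma$. The numbers $N^\pm_d$ are rational, and they vanish unless $0\le n_d\le m(d)$.*

In particular, **if $L$ is nef then every $N_d^-$ is zero.** In that case $\nabla_-$ has a single eigenvalue.

*Proof.* All steps take place over $\mathbb Q$.

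**At the origin.** In the basis of vertical idempotents, the $z$-connection is
$$z\partial_z+\mu_S-z^{-1}\mathrm{diag}\big(\lambda_\pm(c_1)\big)+\rho,$$
where $\rho$ is a matrix over $H(S)$. As $\lambda_+(c_1)-\lambda_-(c_1)$ is a unit, an $H(S)$-linear gauge transformation $1+O(z)$ replaces $\rho$ by a diagonal matrix with entries $\rho_\pm\in H(S)[[z]]$.

The scalar terms of $\rho_\pm$ vanish, because $\mathrm{diag}(-\frac12,\frac12)$ has zero diagonal in the basis $1\pm\xi/2$. The operator $z\partial_z+\frac12\deg$ is invertible on the maximal ideal of $H(S)[[z]]$. So rescaling by units removes $\rho_\pm$.

Call the resulting $H(S)$-linear transformation $\Psi^\circ$. By flatness, it makes the pairing $\pi_*(a(-z)b(z))$ diagonal with scalar entries.

**Extension.** Define $M$ and $\Psi$ by solving (3) order by order in $x$. The connection $\Psi\nabla'\Psi^{-1}=M^{-1}\nabla^\circ M$ is framed: the first expression bounds its pole at $z=0$ and the second controls it at infinity. Uniqueness of the factorization shows that $\Psi$ preserves the pairing.

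This connection is block diagonal. Otherwise let $c_k$ and $u_k$ be the off-diagonal terms of $C(\sum x_i\partial_i)$ and $U$ in the lowest order $k$ where one occurs. By (2),
$$ku_k=c_k+[c_k,\mu],\qquad[U(0),c_k]+[u_k,R]=0.$$
So $c_k$ is killed by $\pm4$ plus an operator that raises $\mu$-degree. Thus $c_k=u_k=0$.

**Flat coordinates.** On each block, the closed form $C\cdot1$ equals $d\tau_\pm+d\log y$. This defines $\tau_\pm$, given the stated initial values. The Jacobian at the origin is $(\lambda_+,\lambda_-)$, which is invertible.

On each block, $1$ is a cyclic vector for the commuting matrices of $C$. They therefore define a product $\star^\pm$, for which $d\tau_\pm$ is a ring homomorphism. A matrix $C(v)$ vanishes as soon as $C(v)1$ does.

Hence $dC=0$ shows that $\star^\pm$ is independent of $\tau_\mp$, satisfies the string and divisor equations, and has a potential. The last equation of (2) gives the stated Euler field, and also
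$$(c^\pm\cdot d-t\partial_t)\Phi_d=\Phi_d.\tag{8}$$

**Polynomiality.** The function $m$ is superadditive, so
$$\mathcal R=\Big\{\sum y^df_d(t):\deg f_d\le m(d)\Big\}$$
is a ring. A curve in $|d|$ passes through at most $m(d)$ general points. So on the line $\tau=tF$ the structure constants of $X$ lie in $\mathcal R$.

On this line, $M'=e^{tF/z}M_1$, where the coefficients of $M_1$ lie in $\mathcal R$. As $\Psi^\circ$ is $H(S)$-linear, the factorization (3) shows that the coefficients of $\Psi$ lie in $\mathcal R$. It also shows that $\tau_\pm-\tau_\pm(0)-tp$ has entries in $\mathcal R$ that vanish at $y=0$.

By induction on $d$, it follows that $\Phi_d$ is a polynomial of degree at most $m(d)$, and that the product at $y=0$ is the cup product. Now (8) finishes the proof. ∎

### 6.3 The positive block

Write $N_d=N_d^+$.

**Lemma 6.** *If $d$ is the class of a smooth rational curve with $d^2\ge0$, and $S\neq\mathbb P^2$, then $N_d=2^{\Delta\cdot d}$. The same holds for a line in $\mathbb P^2$.*

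*Proof.* Put $n=n_d=m(d)=d^2+1$ and $k=\Delta\cdot d$. There is one curve $C\in|d|$ through $n$ general points. The surface $\Sigma=\pi^{-1}(C)$ is smooth, with $k$ singular fibres.

A stable map over $d$ that meets the $n$ corresponding fibres lies in $\Sigma$. The normal direction contributes the cohomology of $\mathcal O_C(C)(-n)=\mathcal O(-1)$, which is zero. Hence
$$(w,a):=\sum_{\pi_*\beta=d}\langle F,\dots,F,a\rangle^X_\beta=\sum_{\sigma}\langle a|_\Sigma\rangle^\Sigma_\sigma,$$
with $n$ insertions of $F$, and with $\sigma$ running over section classes.

For $k\ge1$, deform $\Sigma$ to the blow-up of $\mathbb P^1\times\mathbb P^1$ at $k$ general points. Only sections of self-intersection $-1$ or $0$ contribute, each class with invariant $1$. There is exactly one such class for each subset of the $k$ points. For $k=0$ there is one class in all.

A $(-1)$-section contributes its own class to $w$, and a $0$-section contributes $\pi^*d$. The map $\lambda_+$ sends both to $d$ modulo $p$. So $\lambda_+(w)\equiv2^kd$ modulo $p$.

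Suppose $S\ne\mathbb P^2$. Choose a divisor $D$, not proportional to $d$, with $D\cdot d\ne0$. On the line $\tau=tF$, compare the coefficients of $y^dt^{n-1}/(n-1)!$ in
$$d\tau_+(F\star D)=d\tau_+(F)\star^+d\tau_+(D).$$
The entries of $F\star D$, of $d\tau_+(F)-p$, and of the quantum part of $p\,\star^+$ lie in $\partial_t\mathcal R$. Also $m(d_1)+m(d_2)<n$ for every nontrivial splitting $d=d_1+d_2$, because $C$ is irreducible.

So products of two terms of positive order in $y$ do not contribute. Modulo $D$ and $p$, what remains is $(D\cdot d)\lambda_+(w)\equiv(D\cdot d)N_d\,d$.

For $\mathbb P^2$, compare instead the coefficients of $y$ in $d\tau_+(F\star F)=d\tau_+(F)\star^+d\tau_+(F)$, modulo $p$. ∎

**Proposition 7.** *There is a character $\varepsilon:\operatorname{Pic}S\to\mathbb Q^\times$ with $N_d=\varepsilon(d)N_d^S$, where the $N_d^S$ are the genus zero Gromov–Witten invariants of $S$.*

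*Proof.* For $\mathbb P^2$, use Lemma 6 and Kontsevich's recursion. Otherwise choose a birational morphism from $S$ to a Hirzebruch surface $\mathbb F$. Let $f$ be the fibre class, $e_1,\dots,e_k$ the total exceptional classes, and $\Lambda_e$ their span. Let $H$ be the pull-back of an ample class on $\mathbb F$.

For $D\cdot d=0$, the WDVV equation with insertions $D,D,D',D'$ and $D'\cdot d=1$ reads
$$D^2\,\Phi_d'=-\tfrac12\sum_{d_1+d_2=d}(D\cdot d_1)^2(d_1\cdot d_2)\,\Phi_{d_1}\Phi_{d_2}.\tag{9}$$

**Contracted classes.** Let $\mathcal S=\{v\in\Lambda_e:N_v\ne0\}$. For $v\in\mathcal S$ we have $m(v)=0$, so $c^+\cdot v=1$. In any splitting of $f$, one part is contracted. Since $N_f\ne0$, equation (9) with $d=f$ shows that no nonzero $D\in\Lambda_e$ is orthogonal to $\mathcal S$.

Consider the operator $G=\sum_{v\in\mathcal S}N_vy^v\,v\otimes v$ on the definite space $\Lambda_e\otimes\mathbb R$. By associativity its logarithmic derivatives commute, and $G$ is one of them. It is self-adjoint over a formally real field, hence diagonalizable. Since it commutes with its derivatives, its spectral projectors are constant.

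Each coefficient $v\otimes v$ is therefore scalar on each eigenspace of $G$. It follows that $\mathcal S$ is an orthogonal basis. Parseval's identity for $\sum e_i$ gives $k=\sum_{v\in\mathcal S}1/|v^2|$. Hence $\mathcal S=\{e_1,\dots,e_k\}$.

**Uniqueness.** Let $s$ be the class on $\mathbb F$ with $s\cdot f=1$ and $c^+\cdot s\in\{1,2\}$. Define $\varepsilon$ multiplicatively, with the values $N_{e_i},N_f,N_s$ on the basis $e_i,f,s$. This makes sense on effective classes even if $N_s=0$.

Both $N$ and $\varepsilon N^S$ satisfy WDVV. Their difference $\delta$ vanishes on $\Lambda_e$, $f$ and $s$. Suppose $\delta\ne0$, and consider the classes $d$ with $\delta_d\ne0$ for which $(d\cdot f,d\cdot H)$ is lexicographically least.

Take divisors $D,D',D''$ from $\mathbb F$ with $D'\cdot d=0$ and $(D\cdot D')(D''\cdot d)\ne0$. The equation $(D\star D',D''\star p)=(D\star D'',D'\star p)$ expresses $\Phi_d''$ through smaller classes. So $n_d\le1$. Among these classes, choose $d$ with $n_d$ maximal.

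Apply (9) to $d+e_i$, with $D\in e_i+\mathbb QH$. It gives $(d\cdot e_i)N_{e_i}\delta_d=0$. So $d$ comes from $\mathbb F$. With $a=d\cdot f$, we then have $d^2=a(n_d+1-2a)$.

If $n_d=1$, then (9) with $D$ from $\mathbb F$ forces $d^2=0$. So $d$ is $f$ or $s$, a contradiction.

If $n_d=0$, then $a>0$. The two solutions therefore agree on classes orthogonal to $f$, where they are supported on $e_i$, $f-e_i$ and $f$. Apply (9) to $d+f$ with $D=(d+f)^2f-a(d+f)$, and also use $(f\star H,f\star p)=(f\star f,H\star p)$. These give
$$(d^2+2a)\,\delta_{d+f}=a^3N_f\delta_d,\qquad\delta_{d+f}=a^2N_f\delta_d.$$
Hence $d^2=-a$. So $a=1$ and $d=s$, again a contradiction.

Finally, Lemma 6 applied to a general positive section shows that $N_s\ne0$. ∎

## 7. Proof of Theorem C

**The lattice of the positive block.** Let $X/S$ be any standard conic bundle with $\Delta\ne\emptyset$. By (6) and (7),
$$\big(\vartheta^2+\tfrac12\Delta\vartheta-\gamma-q\Delta-4q^2\big)J=0,$$
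so
$$J=q^\xi e^{-2q}\,{}_1F_1\big(\tfrac12+\xi+\tfrac12\Delta;\ 1+2\xi+\tfrac12\Delta;\ 4q\big).$$
By (5) and the duplication formula, $J\sim\mathrm{const}\cdot e^{2q}q^{-1/2}\mathcal A$, where
$$\mathcal A=2^\Delta\,\frac{\Gamma(1+2\xi+\frac12\Delta)\,\Gamma(1+\xi+\frac12\Delta)}{\Gamma(1+2\xi+\Delta)}=2^\Delta\,e^{c_X\mathrm{pt}}\,\widehat\Gamma_X\widehat\Gamma_S^{-1}$$
for a constant $c_X$. The second equality follows by comparing logarithms in $H^2$ and $H^4$, using (6).

By Proposition 7, $\nabla_+$ is the quantum connection of $S$ with its parameter shifted by $\log\varepsilon\in H^2(S)$. This shift multiplies the labels of $S$ by $e^{-\log\varepsilon}$. So by (iii), the flat section of $S$ labelled $\widehat\Gamma_S\mathrm{Ch}\,G$ corresponds, up to one common scalar, to the label
$$e^{\kappa_X}\,\widehat\Gamma_X\mathrm{Ch}\,\pi^*G,\qquad\kappa_X=\pi^*(\Delta\log2-\log\varepsilon)+c_X\mathrm{pt}.\tag{10}$$

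**The minimal model.** Now let $X/S$ be minimal. Then $\nabla_+$ converges by Corollary 4, and $\nabla_-$ has no quantum corrections. By §6.1, the only eigenvalue on $H^3(X)$ is that of $\nabla_-$. So $X$ converges, by Lemma 2.

The sublattice $\pi^*K(S)$ is unimodular. By (10) and (i), the spaces $W_\pm$ therefore split $\Lambda_{\kappa_X}(X)$. By (ii) and Corollary 4, this lattice is compatible.

Its atoms have rank one, except for the one on $W_-$. That atom has rank $b_2(S)+2\ge3$ and odd multiplicity $b_3(X)$. Its lattice is $\{G:\chi(G,\pi^*K(S))=0\}$, which is isometric to $B(X)$ by tensoring with $\omega_X$.

**Removing the divisor part of the twist.** Proposition 3 requires the twist to vanish on each centre, so we must remove its $H^2$-component.

The surface $S$ is dominated by a blow-up $S_1$ of $\mathbb P^2$ at distinct points. This follows by induction on the number of blow-ups needed to dominate $S$. If the next centre lies on the exceptional curve over a point $x_1$, first perform the quadratic transformation at $x_1$ and two general points.

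Let $X_1/S_1$ be as in (G2). By (G5), it is connected to $X$ through varieties over $S$, by centres lying over points of $S$. The twist vanishes on these centres. So $X_1$ converges and $\Lambda_\kappa(X_1)$ is compatible, where $\kappa$ is the pull-back of $\kappa_X$ modulo $H^6$.

The group $\operatorname{Pic}S_1$ is generated by the class of a line and the classes of the lines through the blown-up points. By Lemma 6, we may therefore take $\kappa_{X_1}\in H^6$.

By (ii), (10) and Corollary 4, there is a basis $G_j$ of $K(S_1)$ such that each vector $e^{\kappa_{X_1}}\widehat\Gamma_{X_1}\mathrm{Ch}\,\pi^*G_j$ spans a Stokes summand $V_u$ and has $\chi$-square $\pm1$. Comparing lowest-degree terms shows that this vector is a rational multiple of a generator of $\Lambda_\kappa\cap V_u$. That lattice is unimodular, so the vector is itself a generator.

Taking $G=\mathcal O$, we get $e^{\kappa_{X_1}}\widehat\Gamma_{X_1}\in\Lambda_\kappa(X_1)$. So the $H^2$-component of $\kappa$ lies in $2\pi i\,H^2(X_1,\mathbb Z)$. It can be absorbed by tensoring with a line bundle. Thus $\Lambda_\kappa(X_1)=\Lambda_{c\,\mathrm{pt}}(X_1)$ for some $c$.

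**Conclusion.** The point class restricts to zero on every centre. So Proposition 3 applies along any weak factorization of $X_1\dashrightarrow Y$. Each step adds or removes only atoms of rank at most two. ∎

## 8. Proofs of Theorems B and A

**Proof of Theorem B.** Apply Theorem C with $Y=X'$. The unique eigenvalue of $X'$ of multiplicity at least three is that of its own block $\nabla_-$. So $b_3(X')=b_3(X)$, and $B(X)\cong\Lambda_{c\,\mathrm{pt}}(X')\cap W_-$.

By (10), this intersection is isometric to the group of $G\in B(X')\otimes\mathbb C$ such that
$$G+c'\operatorname{rk}(G)[\mathcal O_{\rm pt}]\in K(X'),$$
for a certain constant $c'$. Applying $\pi'_*$ shows that $c'\operatorname{rk}G\in\mathbb Z$, so $G\in B(X')$. A unimodular sublattice of full rank is the whole lattice. Hence $B(X)\cong B(X')$.

Next we recover $L^2$ from $B(X)$. Define the Serre operator $T$ by $\chi(a,b)=\chi(b,Ta)$, and put $N=\log T$. By (i), $W_-$ is $H(S)$-linearly identified with $H(S)$, with a form proportional to $(e^{\pi i\mu}e^{\pi iL}a,b)$. So $T$ acts on labels by $e^{2\pi iL}$, and $N$ multiplies Chern characters by $\pi^*L$.

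Let $g=[\mathcal O_\ell(-1)]\in B(X)$. It is primitive, since $\chi(\mathcal O(-\xi),g)=1$. For $G\in B(X)$ we have $\chi(G,g)=\frac12\operatorname{rk}G$ and $G\otimes\mathcal O_F=2\operatorname{rk}(G)\,g$. Therefore
$$N^2G=4L^2\,\chi(G,g)\,g .$$
If $N^2\ne0$, its image determines $\pm g$. So the lattice determines $L^2$. It also detects whether $L\equiv0$, which is equivalent to $N=0$.

Finally $K_S^2=12-\operatorname{rk}B(X)$, and (G4) gives
$$\tfrac12b_3(X)=2L^2-3L\cdot K_S+K_S^2 .$$
So $K_S^2$, $L\cdot K_S$ and $L^2$ are the same for $X$ and $X'$. ∎

**Proof of Theorem A.** If all $P_m$ vanish for both bundles, there is nothing to prove. By symmetry and (G1), we may assume that $X/S$ is minimal.

In the small quantum cohomology of $\mathbb P^3$, the operator $U$ has simple eigenvalues. For a smooth cubic threefold, the multiplicities on even cohomology are $2,1,1$. Generic multiplicities are no larger. By Theorem C, neither variety is birational to $X$.

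So $P_1(X'/S')\ne0$ by (G3), and we may assume that $X'/S'$ is minimal too. By Theorem B and its proof, the two bundles have the same $L^2$ and $L\cdot K_S$, and $L\equiv0$ holds for both or neither. By abundance for log surfaces, $L$ is semiample.

*Case 1: $L\equiv0$.* Then $2L\sim0$, so $P_m=1$.

*Case 2: $L^2>0$.* The divisor $2mL-(K_S+\frac12\Delta)$ is nef and big. Kawamata–Viehweg vanishing gives
$$P_m=1+2m^2L^2-m\,L\cdot K_S .$$

*Case 3: $L^2=0$ and $L\not\equiv0$.* Then $L$ defines a fibration $S\to\mathbb P^1$. Its general fibre $f$ satisfies $2K_S\cdot f=-\Delta\cdot f\le0$.

If $L\cdot K_S<0$, then $f$ is rational and $2L\sim-(L\cdot K_S)f$. So $P_m=1-m\,L\cdot K_S$.

If $L\cdot K_S=0$, the fibration is elliptic and $\Delta$ is vertical. Then $0\le b_3(X)=\frac12\Delta^2\le0$. So $\Delta$ is a sum of rational multiples of fibres, and $K_S$ is proportional to $f$.

Thus $S$ is a relatively minimal rational elliptic surface. We have $f\sim-eK_S$ for some $e\ge1$, and $h^0(-jK_S)=1+\lfloor j/e\rfloor$ for $j\geq 0$. Also $\Delta\sim-\delta K_S$ with $\delta\ge3$.

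If $\delta\ge4$ for either bundle, Sarkisov's theorem and (G1) finish the proof. Otherwise $\delta=3$ for both, and $P_m=1+\lfloor m/e\rfloor$. Each connected component of $\Delta$ is a whole fibre or the reduction of the unique multiple fibre. So $\Delta$ has $1$, $2$ or $3$ connected components according as $e=3$, $2$ or $1$. By (G4), $e$ is the same for both bundles. ∎

**Remark.** When $L$ is big, the proof gives a formula for $P_m$ that does not mention a conic bundle structure. On any smooth projective model, take the unique atom of rank $r\ge3$. Let $b$ be its odd multiplicity. Define $v$ by $N^2=v\,\chi(\cdot,g)\,g$, where $g$ is a primitive vector in the line spanned by the image of $N^2$. Then
$$P_m=1+\frac v2\,m^2+\frac{b-v+2r-24}{6}\,m .$$
For a discriminant of degree $7$ in $\mathbb P^2$, we have $(r,b,v)=(3,28,1)$, and the formula gives $P_m=\binom{m+2}2$.
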